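\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{prop*}{Proposition}
\def\R{\mathbb{R}}
\def\Q{\mathbb{Q}}
\def\G{\mathcal{G}}
\def\GR{\Gamma_{\mathbb{R}}}
\def\half{\tfrac{1}{2}}
\DeclareMathOperator*{\Res}{Res}

\title{A Disproof of The Goldfeld--Hoffstein Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E^{\pm}(X)$ be the error term in the asymptotic formula for $\sum_{0<\pm d\leq X}L(\half,\chi_d)$, where $d$ runs over fundamental discriminants. Goldfeld and Hoffstein conjectured that the error in this mean value is $O(X^{1/4+\epsilon})$. We prove unconditionally that
\[\liminf_{X\to\infty}\frac{E^+(X)}{X^{1/3}\log X}<0\quad\text{ and }\quad\limsup_{X\to\infty}\frac{E^-(X)}{X^{1/3}\log X}>0.\]
Under the Riemann Hypothesis for $\zeta(s)$ alone, the smoothed mean value has a secondary term of size $X^{1/3}\log X$ and a remainder $O(X^{1/4+\epsilon})$.
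\end{abstract}

\maketitle

\section{Introduction}
For a fundamental discriminant $d$, let $\chi_d$ be the Kronecker symbol $\left(\frac{d}{\cdot}\right)$ and let
\[L(s,\chi_d)=\sum_{n=1}^\infty\frac{\chi_d(n)}{n^s}\quad\text{ for }\Re(s)>1.\]
We count $1$ among the fundamental discriminants. Put $\GR(s)=\pi^{-s/2}\Gamma(s/2)$, and let $\delta=\delta(d)$ be $0$ for $d>0$ and $1$ for $d<0$. The function
\[\Lambda(s,\chi_d):=|d|^{s/2}\GR(s+\delta)L(s,\chi_d)\]
is invariant under $s\mapsto1-s$. It is entire, apart from simple poles at $0$ and $1$ when $d=1$.

Jutila \cite{Ju} showed that there are linear polynomials $P^\pm$ such that
\begin{equation}\label{eq:moment}
\sum_{0<\pm d\leq X}L\left(\half,\chi_d\right)=XP^\pm(\log X)+E^\pm(X),\qquad E^\pm(X)\ll X^{3/4+\epsilon}.
\end{equation}
Goldfeld and Hoffstein \cite{GH} ordered the fields $\Q(\sqrt m)$ by the square-free integer $m$. Using Eisenstein series of half-integral weight they obtained the error $O(X^{19/32+\epsilon})$, and they conjectured that it is in fact
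\begin{equation}\label{eq:conj}
O(X^{1/4+\epsilon}).
\end{equation}
For smoothed sums the error $O(X^{1/2+\epsilon})$ is essentially implicit in their work, and Young \cite{Yo} proved it by a recursive method for the discriminants $8m$. Alderson and Rubinstein \cite{AR} have studied the remainder numerically.

Evidence against (\ref{eq:conj}) came from function fields, where Florea \cite{Fl} discovered a secondary term that corresponds to $X^{1/3}\log X$. Her proof uses the Riemann Hypothesis for curves. Over $\Q$, such a term has been derived conditionally, from the Riemann Hypothesis (RH) together with the generalized Lindel\"of hypothesis.\footnote{We recall this from a recent preprint of M.~\v Cech. The attribution is from memory, and the result is not used here.} For the third moment, a secondary term of size $X^{3/4}$ was established by Diaconu and Whitehead \cite{DW}. The term in the first moment lies below $X^{1/2}$, an exponent that the zeros of $\zeta(2w)$ obstruct even in the count of the discriminants themselves.

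In this article we disprove (\ref{eq:conj}) without any hypothesis.

\begin{thm}\label{thm:1}
There are explicit constants $C^+<0<C^-$ such that
\begin{align*}
&\text{(A)}&\liminf_{X\to\infty}\frac{E^+(X)}{X^{1/3}\log X}&\leq C^+,\\
&\text{(B)}&\text{and }\ \limsup_{X\to\infty}\frac{E^-(X)}{X^{1/3}\log X}&\geq C^-.
\end{align*}
The same holds, with other constants, if the sum in (\ref{eq:moment}) is taken over the discriminants of $\Q(\sqrt m)$ with $m$ square-free and $1<\pm m\leq X$. For the discriminants $8m$ with $m$ odd, it holds with $E^+$ and $E^-$ interchanged.
\end{thm}

The passage from a pole to large values of a prescribed sign is classical, and we use it in the following form.

\begin{prop*}
Let $A(w)=\sum a_nn^{-w}$ have real coefficients and converge for $\Re(w)>1$. Suppose that it is meromorphic for $\Re(w)>1/4$, that it has no real pole $w>1/3$ except $w=1$, and that $A(w)\sim c\,(w-\frac13)^{-2}$ as $w\to\frac13$. Put $E(X)=\sum_{n\leq X}a_n-\Res_{w=1}A(w)X^w/w$. Then
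\[\liminf_{X\to\infty}\frac{E(X)}{X^{1/3}\log X}\leq3c\leq\limsup_{X\to\infty}\frac{E(X)}{X^{1/3}\log X}.\]
\end{prop*}
\begin{proof}
Suppose that $E(X)\leq CX^{1/3}\log X$ for all large $X$. If $M(w)$ is the polar part of $A(w)/w$ at $1$, then for $\Re(w)>1$
\[\int_1^\infty\left(CX^{1/3}\log X-E(X)\right)\frac{dX}{X^{w+1}}=\frac{C}{(w-\frac13)^2}-\frac{A(w)}{w}+M(w).\]
The right side is regular at every real $w>1/3$. By Landau's theorem \cite[Lemma~15.1]{MV}, the integral converges and the identity persists for $w>1/3$. The left side is bounded below as $w\downarrow1/3$, so $C\geq3c$. For the other inequality, replace $A$ by $-A$.
\end{proof}

Only real poles matter in this criterion, so the complex zeros of $\zeta(2w)$ do no harm. The task is to continue the Dirichlet series past $1/3$. For $j\in\{0,2,3\}$ define
\[A_j^\pm(w):=\sum_{\substack{\pm d>0\\ 2^j\| d}}\frac{L(\half,\chi_d)}{|d|^w}\quad\text{ for }\Re(w)>1.\]

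\begin{thm}\label{thm:2}
The function $\zeta(2w)^2A_j^\pm(w)$ is holomorphic for $\Re(w)>1/4$, except for poles of order at most two at $w=1$ and $w=1/3$. Away from these points it grows at most polynomially in closed vertical strips. Further,
\[A_j^\pm(w)\sim c_j^\pm\left(w-\tfrac13\right)^{-2}\quad\text{ as }w\to\tfrac13,\]
where $c_j^\pm\neq0$ is given by (\ref{eq:const}).
\end{thm}

This also yields a corrected form of the conjecture for smoothed sums. We write $\tau$ for the divisor function.

\begin{thm}\label{thm:3}
Let $\Phi\geq0$ be a non-zero smooth function with compact support in $(0,\infty)$. For each choice of sign there are polynomials $P_1,P_2$ of degree at most one and $Q_1,Q_2$ of degree exactly one such that, for any $\epsilon>0$, the following hold.

\noindent (A) Unconditionally,
\[\sum_{\pm d>0}\sum_{m\geq1}\tau(m)L\left(\half,\chi_d\right)\Phi\left(\frac{|d|m^2}{X}\right)=XP_1(\log X)+X^{1/3}Q_1(\log X)+O(X^{1/4+\epsilon}).\]
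(B) If $\zeta(s)\neq0$ for $\Re(s)>\Theta$, where $1/2\leq\Theta\leq1$, then
\[\sum_{\pm d>0}L\left(\half,\chi_d\right)\Phi\left(\frac{|d|}{X}\right)=XP_2(\log X)+X^{1/3}Q_2(\log X)+O(X^{\Theta/2+\epsilon}).\]
\end{thm}

In particular the error in (B) is $O(X^{1/4+\epsilon})$ under RH, with no assumption on Dirichlet $L$-functions. We do not obtain a new upper bound for the unsmoothed error $E^\pm(X)$.

The usual combination of the approximate functional equation with Poisson summation stops at $\Re(w)=1/2$. There the square-free condition produces Euler factors $(1-p^{-2v})^{-1}$, which prevent the contour from crossing $\Re(v)=0$. We insert into the approximate functional equation an even weight, depending on $d$, that removes these factors.

In Section~\ref{sec:weight} we construct the weight and collect some lemmas. In Section~\ref{sec:poisson} we transform the weighted sum by two Poisson summations. The theorems are proved in Section~\ref{sec:proofs}.

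\section{Construction of The Weight}\label{sec:weight}
From now on $d,n,k$ denote fundamental discriminants, which we identify with the elements of $\Q^\times/\Q^{\times2}$, and $p$ denotes an odd prime. We write $\zeta_o$ and $L_o$ for $\zeta$ and $L$ with the Euler factor at $2$ removed.

Let $\G=\R^\times/\R^{\times2}\times\Q_2^\times/\Q_2^{\times2}$, a group of order $16$. The product of Hilbert symbols $(a,b):=(a,b)_\infty(a,b)_2$ is a non-degenerate symmetric pairing on $\G$. For a function $f$ on $\G$ put
\[\widehat f(b):=\frac14\sum_{a\in\G}f(a)(a,b).\]
The number $\delta(d)$, the value $\chi_d(2)$ and the exponent $j(d)$ of $2$ in $d$ depend only on the image of $d$ in $\G$. The $2$-adic classes $1,5$ have $j=0$ and $\chi(2)=1,-1$ respectively. The classes $-1,-5$ have $j=2$, and the other four have $j=3$. Define
\[\ell(s,a):=\GR(s+\delta(a))\cdot\frac{2^{j(a)s/2}}{1-\chi_a(2)2^{-s}},\qquad\rho(s,a):=\frac{\ell(1-s,a)}{\ell(s,a)}.\]
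We write $\rho=\rho_\infty\rho_2$ according to the two factors of $\ell$. The functional equation reads
\begin{equation}\label{eq:fe}
L_o(s,\chi_n)=\rho(s,n)L_o(1-s,\chi_n)\prod_{p\mid n}p^{1/2-s}.
\end{equation}

The first lemma is Poisson summation over square classes, a device that is familiar from \cite{Wr}. It takes the place of the summation formula of \cite{So}.

\begin{lem}\label{lem:poisson}
If $\sum_p(|\alpha_p-1|+|\beta_p|+|\gamma_p|)<\infty$, then
\[\sum_df(d)\prod_{p\nmid d}(\alpha_p+\chi_d(p)\beta_p)\prod_{p\mid d}\gamma_p=\sum_n\widehat f(n)\prod_{p\nmid n}(\alpha_p+\chi_n(p)\gamma_p)\prod_{p\mid n}\beta_p.\]
\end{lem}
\begin{proof}
Every square class is uniquely $cm$ with $c\in U=\{\pm1,\pm2\}$ and $m$ odd, positive and square-free. Expand both sides, as absolute convergence permits. For coprime $m,l$ of this kind, the coefficients of $\prod_{p\mid m}\gamma_p\prod_{p\mid l}\beta_p\prod_{p\nmid ml}\alpha_p$ on the two sides are
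\[\sum_{c\in U}f(cm)\left(\frac{cm}{l}\right)\quad\text{ and }\quad\sum_{c\in U}\widehat f(cl)\left(\frac{cl}{m}\right).\]
By the product formula for the Hilbert symbol, $(m,cl)=\left(\frac{cl}{m}\right)\left(\frac ml\right)$ and $(c,l)=\left(\frac cl\right)$, and the pairing is trivial on $U\times U$. As $U$ has order $4$ in $\G$, it is its own annihilator. So the second coefficient equals
\[\left(\frac ml\right)\frac14\sum_{a\in\G}f(a)\sum_{c\in U}(am,cl)=\left(\frac ml\right)\sum_{c\in U}f(cm)(c,l),\]
which is the first.
\end{proof}

The next identity is a form of the known formula for the metaplectic gamma factor (compare \cite{RS}). We check it directly.

\begin{lem}\label{lem:gamma}
As meromorphic functions of $v$,
\[\frac14\sum_{a\in\G}\rho(v,a)(a,b)=\rho(2v-1,1)\,\rho\left(\tfrac32-v,b\right).\]
\end{lem}
\begin{proof}
The sum factors over the two places. We have
\[\rho_\infty(v,a)=2(2\pi)^{v-1}\Gamma(1-v)\sin\frac{\pi(v+\delta(a))}{2}\]
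and $\sin\frac{\pi v}2+(-1)^\delta\cos\frac{\pi v}2=\sqrt2\sin\frac\pi2\left(\frac32-v+\delta\right)$. Hence
\begin{equation}\label{eq:arch}
\sum_{a=\pm1}\rho_\infty(v,a)(a,b)_\infty=2^{2v-1}\rho_\infty(2v-1,1)\rho_\infty\left(\tfrac32-v,b\right).
\end{equation}
At $2$, put $\theta=2^{1/2-v}$. Then $\rho_2(v,a)=\theta^{j(a)}$ if $j(a)>0$, and
\[S:=\rho_2(v,1)+\rho_2(v,5)=\frac{2\theta^2}{2\theta^2-1},\quad D:=\rho_2(v,1)-\rho_2(v,5)=\frac{2\sqrt2\,\theta(1-\theta^2)}{2\theta^2-1}.\]
Recall that $(5,b)_2=-1$ exactly when $j(b)=3$, and that $(a,b)_2=-1$ when $j(a)=j(b)=2$. Thus, for $j(b)=0,2,3$ respectively, the sum $\sum_a\rho_2(v,a)(a,b)_2$ equals
\[S+2\theta^2+4\chi_b(2)\theta^3,\qquad S-2\theta^2,\qquad D,\]
while $\rho_2(\frac32-v,b)$ equals
\[\frac{1-\chi_b(2)/(2\theta)}{1-\chi_b(2)\theta},\qquad(\sqrt2\,\theta)^{-2},\qquad(\sqrt2\,\theta)^{-3}.\]
In each case the ratio is $8\theta^4(1-\theta^2)/(2\theta^2-1)=4\cdot2^{1-2v}\rho_2(2v-1,1)$. Multiplying by (\ref{eq:arch}) gives the lemma.
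\end{proof}

\begin{lem}[Heath-Brown]\label{lem:HB}
For $\Re(s)\geq1/2$ and $K\geq1$,
\[\sum_{1<|k|\leq K}|L(s,\chi_k)|^2\ll_\epsilon\big(K(1+|\Im(s)|)\big)^{1+\epsilon}.\]
\end{lem}
\begin{proof}
Theorem~2 of \cite{HB} gives this bound for the fourth moment on $\Re(s)=1/2$. Apply the Cauchy--Schwarz inequality and the Phragm\'en--Lindel\"of principle.
\end{proof}

We now define the weight. Given $w$ and $v$, we always write
\[\sigma=\Re(w),\qquad\xi=w-v,\qquad u=w+\xi=2w-v,\qquad s=\half+2\xi.\]
Put $t_p=p^{-1/2-2w}(1-p^{-2w})^{-2}$ and
\begin{equation}\label{eq:G}
G_d(\xi):=\prod_p\left(\frac{1-\chi_d(p)p^{-1/2-2w}}{(1-p^{-2u})(1-p^{-2v})}+\chi_d(p)t_p\right).
\end{equation}
The first summand is the factor by which non-fundamental discriminants enter the double Dirichlet series of \cite{GH}. The second is independent of $\xi$, and cancels the dependence on $d$ at $\xi=0$. So
\[G_d(-\xi)=G_d(\xi)\quad\text{ and }\quad G_d(0)=\zeta_o(2w)^2.\]
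For $\Re(u),\Re(v)\geq2$, the product is holomorphic and is bounded uniformly in $d$.

Fix a sign and $j\in\{0,2,3\}$. This fixes $\delta$. Let $\mathcal C\subset\G$ be the set of classes with this sign and this $j$, and define
\begin{align*}
B(w)&:=\half\GR\left(\half+\delta\right)\zeta_o(2w)^2A_j^\pm(w),\qquad W(\xi):=\frac{1-16\xi^2}{\xi},\\
Y(w,v)&:=\GR(s+\delta)\sum_{d\in\mathcal C}L(s,\chi_d)G_d(\xi)|d|^{-v}.
\end{align*}

\begin{lem}\label{lem:afe}
For $\sigma\geq3$,
\[B(w)=\frac1{2\pi i}\int_{(2)}Y(w,v)W(\xi)\,dv.\]
\end{lem}
\begin{proof}
The function $F(\xi)=(1-16\xi^2)\Lambda(\half+2\xi,\chi_d)G_d(\xi)$ is even. It is holomorphic and decays rapidly in the strip $|\Re(\xi)|\leq\sigma-2$, also when $d=1$. By the residue theorem,
\[\half F(0)=\frac1{2\pi i}\int_{(\sigma-2)}F(\xi)\frac{d\xi}{\xi}.\]
Multiply by $|d|^{-1/4-w}$ and sum over $d\in\mathcal C$. Everything converges absolutely.
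\end{proof}

\section{The Weight and Poisson Summation}\label{sec:poisson}
For each odd prime $p$ we abbreviate
\[x=p^{-v},\quad y=p^{-u},\quad q=p^{-s},\quad r=p^{v-1},\quad z=\frac{p^{-2w-v}}{(1-p^{-2w})^2},\quad t=(1-y^2)t_p.\]
These satisfy
\begin{equation}\label{eq:rel}
y=\sqrt p\,qx,\qquad q=\sqrt p\,ry,\qquad qx^2=p^{-1/2-2w},\qquad z=\sqrt p\,xt_p.
\end{equation}
Further, put $\mu_p=y+(1-y^2)z$, $\nu_p=1+pr^2yz(1-y^2)$ and
\[\alpha_p=\frac{\nu_p-r^2y\mu_p}{1-r^2}=1+\frac{r^2(1-y^2)\big(1+(p-1)yz\big)}{1-r^2},\qquad\beta_p=\frac{r(\nu_p-y\mu_p)}{1-r^2}.\]
On $\G$ we define
\[f_\xi(a):=\mathbf 1_{\mathcal C}(a)\,\ell\left(\half+2\xi,a\right)2^{-j(w+1/4)},\]
and we let $h$ be the Fourier transform of $a\mapsto\rho(v,a)\widehat{f_\xi}(a)$. Finally, fix $0<\eta<1/100$.

\begin{prop}\label{prop:1}
For $\sigma\geq3$,
\begin{equation}\label{eq:main}
B(w)=P(w)+\frac1{2\pi i}\int_{(-\eta)}\sum_kY_k(w,v)W(\xi)\,dv,
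\end{equation}
where
\begin{align*}
Y_k(w,v)&=h(k)\zeta_o(2s)\zeta_o(2u)\prod_{p\nmid k}(\alpha_p+\chi_k(p)\mu_p)\prod_{p\mid k}\beta_p,\\
P(w)&=\half W(w-1)\widehat{f_{w-1}}(1)\zeta_o(4w-3)\Pi(w),\\
\Pi(w)&=\prod_p\left(1+\frac{(p-1)p^{-4w}}{(1-p^{-2w})^2}\right).
\end{align*}
\end{prop}
\begin{proof}
Let $\Re(v)=2$. The term of $Y$ with index $d$ is $f_\xi(d)$ times a product over odd $p$. By (\ref{eq:G}) and (\ref{eq:rel}), the factor at $p$ is $(1-q^2)^{-1}(1-y^2)^{-1}$ times
\[\frac{1-q^2x^2}{1-x^2}+tq+\chi_d(p)(q+t)\quad\text{ if }p\nmid d,\qquad\frac{x(1-q^2)}{1-x^2}\quad\text{ if }p\mid d.\]
From (\ref{eq:rel}) we get $1+tq=\nu_p$, $\sqrt p\,x(q+t)=\mu_p$ and $qx(q+t)=ry\mu_p$. Hence for $\chi=\pm1$,
\[\frac{1-q^2x^2}{1-x^2}+tq+\chi\frac{x(1-q^2)}{1-x^2}=\frac{1-\chi q^2x}{1-\chi x}+tq=\frac{\nu_p-\chi ry\mu_p}{1-\chi x}.\]
So Lemma~\ref{lem:poisson} gives
\begin{equation}\label{eq:first}
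Y(w,v)=\zeta_o(2s)\zeta_o(2u)\sum_n\widehat{f_\xi}(n)L_o(v,\chi_n)\prod_{p\nmid n}(\nu_p-\chi_n(p)ry\mu_p)\prod_{p\mid n}(q+t).
\end{equation}
No denominator $1-x^2$ remains.

In the strip $-\eta\leq\Re(v)\leq2$ we have $q,t\ll p^{-5/2}$, so the product over $p\nmid n$ is holomorphic and bounded. Also $L_o(v,\chi_n)\ll|n|(1+|v|)$ away from the pole at $v=1$ for $n=1$, and $\widehat{f_\xi}$ decays exponentially in $\Im(v)$. Thus (\ref{eq:first}) converges absolutely in this strip, and we may move the line in Lemma~\ref{lem:afe} to $\Re(v)=-\eta$. The only pole crossed is that of $\zeta_o(v)$, which has residue $\half$. At $v=1$ we have $r=1$ and
\[\nu_p-y\mu_p=(1-y^2)\big(1+(p-1)yz\big),\]
so this pole contributes $P(w)$.

On $\Re(v)=-\eta$ we apply (\ref{eq:fe}) and write $L_o(1-v,\chi_n)$ as an Euler product. The factor at $p\mid n$ becomes $\sqrt p\,x(q+t)=\mu_p$, and the factor at $p\nmid n$ becomes
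\[\frac{\nu_p-\chi_n(p)ry\mu_p}{1-\chi_n(p)r}=\alpha_p+\chi_n(p)\beta_p.\]
Since $|r|=p^{-1-\eta}$, Lemma~\ref{lem:poisson} applies again and gives $Y=\sum_kY_k$.
\end{proof}

\begin{prop}\label{prop:2}
The contribution $J(w)$ of the terms $k\neq1$ to (\ref{eq:main}) is holomorphic for $\sigma>1/4+\eta$, and has polynomial growth in vertical strips.
\end{prop}
\begin{proof}
Let $\Re(v)=-\eta$, and let $\sigma\geq1/4+\eta$ be bounded. Both $u$ and $2w+v$ have real part at least $1/2+\eta$, and $\Re(s)>1$. Uniformly in the imaginary parts,
\[\alpha_p=1+O(p^{-2}),\qquad\beta_p\ll p^{-1-\eta},\qquad\mu_p=p^{-u}+p^{-2w-v}+O(p^{-1-\eta}).\]
Therefore, for $\chi=\pm1$,
\[(\alpha_p+\chi\mu_p)(1-\chi p^{-u})(1-\chi p^{-2w-v})=1+O(p^{-1-\eta}).\]
It follows that
\[Y_k(w,v)=h(k)L_o(2w-v,\chi_k)L_o(2w+v,\chi_k)H_k(w,v),\]
where $H_k$ is holomorphic in $w$ and $H_k\ll|k|^{-1-\eta/2}$. Stirling's formula gives $h(k)\ll(1+|v|)\,e^{-|\Im(\xi)|}$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:HB}, applied on dyadic ranges of $k$,
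\[\sum_{k\neq1}|Y_k(w,v)|\ll(1+|w|+|v|)^3e^{-|\Im(\xi)|},\]
and the series converges locally uniformly. Integration over $v$ completes the proof.
\end{proof}

It remains to study the term $k=1$. Put
\begin{equation}\label{eq:Ep}
e_p(w,v):=\frac{\alpha_p+\mu_p}{1+y}=1+(1-y)\left(z+\frac{r^2\big(1+(p-1)yz\big)}{1-r^2}\right).
\end{equation}
Since $\zeta_o(2u)\prod_p(1+y)=\zeta_o(u)$, the integrand $K(w,v):=Y_1(w,v)W(\xi)$ is
\begin{equation}\label{eq:K}
K(w,v)=\zeta_o(2w-v)\zeta_o(2w+v)\zeta_o(1+4\xi)W(\xi)H(w,v),
\end{equation}
where $H(w,v)=h(1)\prod_pe_p(w,v)(1-p^{-2w-v})$. Consider the region
\[\mathcal R:\qquad\sigma>\tfrac14,\qquad\Re(v)<\half,\qquad\Re(2w+v)>\half.\]
In $\mathcal R$, each of $yz$, $z^2$, $r^2$ and $z-p^{-2w-v}$ is $O(p^{-1-c})$ for some $c>0$, locally uniformly in the real parts. Also $\Re(s)>0$ and $\Re(1-v)>0$, so $f_\xi$ and $\rho(v,\cdot)$ have no poles. Hence $H$ is holomorphic in $\mathcal R$, and is bounded by a polynomial in $|w|+|v|$ times $e^{-|\Im(\xi)|}$. By Lemma~\ref{lem:gamma},
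\begin{equation}\label{eq:h}
h(1)=\frac14\,\rho(2v-1,1)\sum_{a\in\G}f_\xi(a)\rho\left(\tfrac32-v,a\right).
\end{equation}
The first two factors of (\ref{eq:K}) give the residues
\begin{align*}
R_1(w)&:=\Res_{v=2w-1}K(w,v)\quad\text{ for }\tfrac38<\sigma<\tfrac34,\\
R_2(w)&:=\Res_{v=1-2w}K(w,v)\quad\text{ for }\sigma>\tfrac14.
\end{align*}
The first of them will cancel $P(w)$. Similar cancellations between the diagonal and the dual square terms occur in \cite{So,Yo,Fl}.

\begin{prop}\label{prop:3}
The function $P(w)$ is meromorphic for $\sigma>3/8$, with polynomial growth in vertical strips. Its only possible poles there are $w=1/2$ and a pole of order at most two at $w=1$. For $3/8<\sigma<3/4$ we have $P(w)=R_1(w)$.
\end{prop}
\begin{proof}
For $\sigma>3/8$, the function $\Pi(w)$ is $\zeta_o(4w-1)$ times an absolutely convergent Euler product. The function $f_{w-1}$ involves $\ell(2w-\frac32,a)$. The poles of its $2$-adic factor are cancelled by the factor $1-2^{3-4w}$ of $\zeta_o(4w-3)$. Its gamma factor can have a pole only at $w=3/4$, where $W(w-1)$ vanishes. This proves the first two assertions.

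At $v=2w-1$ we have $\xi=1-w$, $y=1/p$ and $r^2=p^{4w-4}$, so (\ref{eq:Ep}) factors as
\[e_p=\big(1+(p-1)yz\big)\frac{1-p^{4w-5}}{1-p^{4w-4}}.\]
As $W$ is odd and $\zeta_o(2w-v)$ has residue $-\half$, we obtain
\[R_1(w)=\half W(w-1)h(1)\zeta_o(4-4w)\Pi(w).\]
Here $\frac32-v=s$, and $f_\xi(a)\rho(s,a)=f_{-\xi}(a)$ by definition. So (\ref{eq:h}) gives $h(1)=\rho(4w-3,1)\widehat{f_{w-1}}(1)$. Finally, $\rho(4w-3,1)\zeta_o(4-4w)=\zeta_o(4w-3)$ by (\ref{eq:fe}).
\end{proof}

\section{Proofs of The Theorems}\label{sec:proofs}
\begin{proof}[Proof of Theorem~\ref{thm:2}]
Let
\[I(w):=\frac1{2\pi i}\int_{(-\eta)}K(w,v)\,dv.\]
The lines $\sigma=(1\pm\eta)/2$ cut the half-plane $\sigma>1/4+\eta$ into three parts. By (\ref{eq:K}), $I(w)$ is holomorphic in each part, with polynomial growth in closed substrips.

We continue (\ref{eq:main}) to the left. As $w$ crosses $\sigma=(1+\eta)/2$, the pole $v=1-2w$ crosses the contour from left to right. Moving the contour to $\Re(v)=-\eta/2$ beforehand, and back afterwards, adds $R_2(w)$. As $w$ crosses $\sigma=(1-\eta)/2$, the pole $v=2w-1$ crosses from right to left. The same procedure with the line $\Re(v)=-2\eta$ subtracts $R_1(w)$. All these moves take place in $\mathcal R$. By Propositions~\ref{prop:2} and~\ref{prop:3}, the continuation of $B$ is therefore
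\[B(w)=J(w)+I(w)+\begin{cases}
P(w)&\text{ if }\sigma>\frac{1+\eta}2,\\
R_1(w)+R_2(w)&\text{ if }\frac{1-\eta}2<\sigma<\frac{1+\eta}2,\\
R_2(w)&\text{ if }\frac14+\eta<\sigma<\frac{1-\eta}2.
\end{cases}\]
From (\ref{eq:K}),
\begin{equation}\label{eq:R2}
R_2(w)=\half\zeta_o(4w-1)\zeta_o(12w-3)W(3w-1)H(w,1-2w).
\end{equation}
Its only possible poles in $\sigma>1/4$ are $w=1/2$ and $w=1/3$. For $w$ near $1/2$, the sum $R_1+R_2$ is the integral of $K/(2\pi i)$ over a fixed small circle around $v=0$, so it is regular at $w=1/2$. Thus $B$ can have poles only at $1$ and $1/3$, and their order is at most two. Since $\eta$ can be varied and taken arbitrarily small, we get the continuation and the growth bound throughout $\sigma>1/4$. The factor $1-2^{-2w}$ does not vanish there, so $\zeta_o(2w)$ may be replaced by $\zeta(2w)$.

We turn to the constant. By (\ref{eq:R2}),
\[B(w)\sim\frac{\zeta_o(\frac13)H(\frac13,\frac13)}{144\,(w-\frac13)^2}\quad\text{ as }w\to\tfrac13.\]
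We evaluate $h(1)$ by (\ref{eq:h}), noting that $\rho(-\frac13,1)=\zeta_o(-\frac13)/\zeta_o(\frac43)$. This gives
\begin{equation}\label{eq:const}
c_j^\pm=\kappa\,b_j\,\frac{\GR(\delta-\frac16)}{\GR(\delta+\frac76)},\qquad\kappa=\frac{\zeta_o(-\frac13)\zeta_o(\frac13)}{288\,\zeta_o(\frac43)\zeta_o(\frac23)^2}\prod_pe_p\left(\tfrac13,\tfrac13\right)\left(1-\frac1p\right),
\end{equation}
where, summing over the $2$-adic classes with $j(a)=j$,
\[b_j=\sum_a\frac{2^{-j/3}\rho_2(\frac76,a)}{1-\chi_a(2)2^{-1/2}}.\]
Explicitly,
\[b_2=b_3=\frac12,\qquad b_0=\sum_{\chi=\pm1}\frac{1-\chi2^{-7/6}}{(1-\chi2^{-1/2})(1-\chi2^{1/6})}=-15.06\ldots.\]
At $w=v=1/3$ we have $0<y,r<1$ and $z>0$, so $e_p>1$ by (\ref{eq:Ep}). The product in $\kappa$ converges absolutely, and hence is positive. As $\zeta_o(-\frac13)>0>\zeta_o(\frac13)$, we have $\kappa<0$. The quotient of gamma factors in (\ref{eq:const}) is negative for $\delta=0$ and positive for $\delta=1$. Consequently
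\begin{equation}\label{eq:sign}
c_j^\pm=\pm\lambda^\pm b_j,\quad\text{ with }\lambda^\pm>0\text{ independent of }j.
\end{equation}
In particular $c_j^\pm\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Up to an additive constant, the Dirichlet series of the three families are
\[A_0^\pm+A_2^\pm+A_3^\pm,\qquad A_0^\pm+4^w(A_2^\pm+A_3^\pm),\qquad A_3^\pm.\]
Since $\zeta(2w)$ has no positive real zero, Theorem~\ref{thm:2} shows that each of them satisfies the hypotheses of the Proposition in the introduction. The residue at $w=1$ is the main term of the mean value. By (\ref{eq:sign}), the corresponding values of $c$ are $\pm\lambda^\pm$ times
\[b_0+1<0,\qquad b_0+4^{1/3}<0,\qquad\half>0.\]
This proves (A) and (B) with $C^\pm=\pm3\lambda^\pm(b_0+1)$, as well as the statements for the other two families.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $A=A_0^\pm+A_2^\pm+A_3^\pm$ and $\widetilde\Phi(w)=\int_0^\infty\Phi(t)t^{w-1}dt$. The function $\widetilde\Phi$ is entire, decays rapidly in vertical strips, and satisfies $\widetilde\Phi(\frac13)>0$. The two sums equal
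\[\frac1{2\pi i}\int_{(2)}\zeta(2w)^2A(w)\widetilde\Phi(w)X^wdw\quad\text{ and }\quad\frac1{2\pi i}\int_{(2)}A(w)\widetilde\Phi(w)X^wdw.\]
We define the polynomials by the residues at $1$ and $1/3$. The pole at $1/3$ has order exactly two, because $b_0+1\neq0$. For (A), move the line to $\sigma=1/4+\epsilon$ and use Theorem~\ref{thm:2}.

Under the hypothesis of (B), $1/\zeta(2w)$ is holomorphic and polynomially bounded for $\sigma\geq\Theta/2+\epsilon$. We move the line there, choosing $\epsilon$ small and so that the line avoids $1/3$. If the pole at $1/3$ is not crossed, then its residue is smaller than the error term.
\end{proof}

\end{document}
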